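\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\St}{\mathsf{A}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\bo}{\mathrm{bo}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\BSpin}{\mathrm{BSpin}}
\newcommand{\MSpin}{\mathrm{MSpin}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\coker}{coker}
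\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\lk}{lk}

\title{Inertia groups of $(n-1)$-connected $(2n+1)$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the inertia group of every closed, smooth, $(n-1)$-connected $(2n+1)$-manifold with $n\geq4$, $n\neq7$, including its intersection with $\bP_{2n+2}$. The cases $n=3,7$ were treated by Crowley and Nordstr\"om, so this finishes the diffeomorphism classification that Wall began in 1967. Apart from $n=4,8,9$, the inertia group is governed by a single mod $2$ cohomology class when $n$ is even, vanishes when $n\equiv1\bmod4$, and is given by a formula in the quadratic linking form and the tangential invariant when $n\equiv3\bmod4$. We also determine, for every $n\geq3$, which homotopy $(2n+1)$-spheres bound $(n-1)$-connected manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
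\tableofcontents

\section{Introduction}

This paper completes the odd-dimensional half of Wall's program to classify highly connected manifolds up to diffeomorphism \cite{Wall62,Wall67}. The even-dimensional half was finished by Senger and Zhang \cite{SZ}, up to the case of the Kervaire invariant problem that has since been settled by Lin, Wang and Xu \cite{LWX}.

\begin{cnv}
Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation. A manifold is \emph{almost closed} if its boundary is a homotopy sphere. Throughout, $M$ is a closed $(n-1)$-connected $(2n+1)$-manifold.
\end{cnv}

For $n\geq3$, almost closed $(n-1)$-connected $(2n+1)$-manifolds were classified by Wall \cite{Wall67} if $n\neq3,7$, and by Crowley \cite{Cro}, following Wilkens, if $n=3,7$. Senger and Zhang decided which of them can be closed up with a disk \cite[Theorems 1.10 and 1.12]{SZ}. The resulting closed manifolds form a single orbit of the group $\Theta_{2n+1}$ of homotopy spheres, and it remains to find the stabilizer.

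\begin{dfn}
The \emph{inertia group} of $M$ is $I(M)=\{\Sigma\in\Theta_{2n+1}: M\#\Sigma\cong M\}$.
\end{dfn}

Senger and Zhang single out this problem as the remaining step. They point out that their methods cannot see the part of $I(M)$ lying in the subgroup $\bP_{2n+2}$ of boundaries of parallelizable manifolds. Our answer uses the following invariants of $M$.

\begin{itemize}
\item The class $\alpha\in H^n(M;\pi_n\BO)$ is the first obstruction to trivializing the stable normal bundle. For $n=4,8$, let $d\geq0$ generate the image of $\alpha\colon H_n(M)\to\Z$. If $n=8$ and $d$ is even, the next obstruction is a well-defined class $\beta\in H^9(M;\F)$; see Section \ref{sec:bordism}.
\item For even $n\neq6$, there is a secondary class $\varphi\in H^{n+1}(M;\F)$, defined in Section \ref{sec:forms}, which plays the role of Wall's invariant $\hat\phi$. On an embedded $(n+1)$-sphere with stably trivial normal bundle $\gamma$, it records whether $\gamma\oplus\RR$ is nontrivial.
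\item For $n\equiv3\bmod4$ and $n\geq11$, the obstruction to stable triviality is a class $\chi\in G=H^{n+1}(M;\Z)$. The torsion subgroup $G_{\mathrm{tor}}$ carries Wall's quadratic form $\psi\colon G_{\mathrm{tor}}\to\Q/\Z$, whose polarization is the linking form $\lk$. If $\chi$ is torsion, put $\rho=0$. Otherwise write $\chi=dx+c$ with $d>0$, $x$ primitive modulo torsion, and $c$ torsion. Put $\rho=d/|S|$, where $S\subset\frac1d\Z/\Z$ is generated by the elements
\[ d\,\psi(s)-\lk(c,s),\qquad s\in G_{\mathrm{tor}},\quad c-ds\in \mathrm{Aut}(G_{\mathrm{tor}},\psi)\cdot c. \]
For example, $\rho=d$ if $G$ is torsion-free.
\end{itemize}

For even $n$, let $\Sigma_K$ be the Kervaire sphere. It is exotic unless $n=2,6,14,30,62$ \cite{Browder69,HHR,LWX}. For $n\equiv3\bmod4$, $n\geq 11$, let $\Sigma_Q$ be the boundary of the plumbing of two $D^{n+1}$-bundles over $S^{n+1}$ which have Euler number zero and stabilize to the same generator of $\pi_{n+1}\BO$. This sphere is known explicitly, and lies in $\bP_{2n+2}$ unless $n=11$ \cite{KR,BHS,BS}. For $n=4,8$, Proposition \ref{prop:48} singles out a sphere $\Sigma_E$ of order two, whose class in $\coker(J)_{2n+1}$ is $\eta\varepsilon$ or $\eta\eta_4$ respectively.

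\begin{thm}\label{thm:main}
Let $M$ be a closed $(n-1)$-connected $(2n+1)$-manifold with $n\geq4$ and $n\neq7$.
\begin{enumerate}
\item Let $n\geq10$ be even. Then $I(M)=0$ if $\varphi=0$, and $I(M)=\an{\Sigma_K}$ if $\varphi\neq0$. If $n=6$, then $I(M)=0$.
\item Let $n\equiv1\bmod4$. Then $I(M)=0$, unless $n=9$ and $\alpha\neq0$. In that case $I(M)$ maps isomorphically onto $\coker(J)_{19}=\Z/2\{\bar\sigma\}$.
\item Let $n\equiv3\bmod4$. Then $I(M)$ is generated by $\rho\,\Sigma_Q$.
\item Let $n=4$ or $8$. Then $I(M)$ is the following subgroup of $\an{\Sigma_K,\Sigma_E}\cong(\Z/2)^2$:
\[
\begin{array}{l|c|c}
 & \varphi=0 & \varphi\neq0\\ \hline
d\text{ odd} & \an{\Sigma_K,\Sigma_E} & \an{\Sigma_K,\Sigma_E}\\
d\equiv2\bmod4 & \an{\Sigma_E} & \an{\Sigma_K,\Sigma_E}\\
4\mid d,\ n=4 & 0 & \an{\Sigma_K}\\
4\mid d,\ n=8,\ \beta=\varphi & 0 & \an{\Sigma_K+\Sigma_E}\\
4\mid d,\ n=8,\ \beta\neq\varphi & \an{\Sigma_E} & \an{\Sigma_K,\Sigma_E}
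\end{array}
\]
\end{enumerate}
\end{thm}

\begin{rmk}
The omitted cases $n=3,7$ are covered by Crowley and Nordstr\"om \cite[\S\S1.5, 1.7]{CN}. The closed manifolds that agree with $M$ outside a disk correspond bijectively to $\Theta_{2n+1}/I(M)$. Thus Theorem \ref{thm:main} supplies the last step of the classification for all $n\geq3$.
\end{rmk}

\begin{rmk}
The exceptional cases occur for simple manifolds. The unit tangent bundle of $S^9$ has inertia group $(\Z/2)^2$. The nontrivial linear $S^{10}$-bundle over $S^9$ has inertia group $\Z/2$.
\end{rmk}

The problem has a long history. Brown and Steer \cite{BrownSteer} showed that the unit tangent bundle of an odd-dimensional sphere absorbs the Kervaire sphere. The action of $\bP_{2n+2}$ on stably parallelizable manifolds was studied by Browder \cite{Browder65}, Kosinski \cite{Kos} and De Sapio \cite{DeS}; see also \cite[\S16]{Wall67}. Stolz \cite{Stolz} and Burklund, Hahn and Senger \cite{BHS} proved that $I(M)\subset\bP_{2n+2}$ in high dimensions, in particular for all $n>232$. Wilkens \cite{Wil} found that the divisibility of $\chi$ matters when $n=3,7$, and his analysis was completed in \cite{CN}. Our proof of part (3) adapts the ideas of these last two papers to even lattices.

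The homotopy-theoretic input is the following result.

\begin{thm}\label{thm:unit}
Let $n\geq3$. The kernel of the unit map $\pi_{2n+1}\Ss\to\pi_{2n+1}\MO\an n$ is the image of $J$, unless $n=4,8,9,11$. In these cases it is generated by the image of $J$ together with $\eta\varepsilon$, $\eta\eta_4$, $\bar\sigma$ and $\eta^3\bar\kappa$ respectively. A homotopy $(2n+1)$-sphere bounds an $(n-1)$-connected manifold exactly when its class in $\coker(J)$ comes from this kernel.
\end{thm}

This was known for $n\equiv3\bmod4$ by Burklund and Senger \cite{BS}, for large $n$ by \cite{Stolz,BHS}, and is elementary for $n\equiv5,6\bmod8$. That $\bar\sigma$ dies in $\MO\an9$ can also be read from Abdallah's calculations \cite{Abd}. Our proof uses no vanishing lines. Outside the exceptional cases, we show that the relevant bordism classes become zero or multiples of $\eta$ or $\nu$ once the connectivity is lowered by at most one, and then apply the theorem of Senger and Zhang in degree $2n$. This also controls the Kervaire invariant, and so gives upper bounds on $I(M)$ inside $\Theta_{2n+1}$ itself. For the lower bounds in parts (1), (2) and (4), we turn bordism classes into mapping tori. Both steps allow arbitrary torsion in $H_n(M)$.

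\subsection{Outline}
Section \ref{sec:background} sets up the bordism groups, the class $\varphi$, and mapping tori. Section \ref{sec:unit} computes boundaries of $(n-1)$-connected $(2n+2)$-manifolds in the generic case, and Section \ref{sec:exceptional} treats $n=4,8,9$. Section \ref{sec:lower} constructs mapping tori. Section \ref{sec:det} proves Theorem \ref{thm:main}.

\section{Background}\label{sec:background}

From now on $n\geq4$. Cohomology has coefficients in $\F$ and homology has coefficients in $\Z$, unless stated otherwise. For almost closed $X$, we write $\hat X$ for $X$ with its boundary coned off. Characteristic numbers of $X$ are taken on $\hat X$.

\subsection{Bordism groups}\label{sec:bordism}
Let $B\to\BO$ be a map from a simply connected space which is an isomorphism on $\pi_i$ for $i\geq n+2$, and let $MB$ be its Thom spectrum. Then $\pi_m(MB/\Ss)$ is the bordism group of $B$-manifolds with framed boundary. Disks define a map $\pi_mB\to\pi_m(MB/\Ss)$, and we set
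\[ \cA_m(B)=\coker\bigl(\pi_mB\to\pi_m(MB/\Ss)\bigr). \]
Multiplication by $\eta$ and by $\nu$ descends to these groups. For $m\geq2n$ the boundary gives a map
\[ \dbar\colon\cA_m(B)\to\coker(J)_{m-1}. \]
Its kernel consists of the classes of closed manifolds. Its image is the kernel of $\coker(J)_{m-1}\to\pi_{m-1}MB$.

Homotopy spheres are stably parallelizable, so an almost closed $B$-manifold $X$ has a class $[X]\in\cA_m(B)$. If $[X]=0$, then $X$ is bordant relative to its boundary to a framed manifold. Odd-dimensional framed surgery \cite{KM} has two further consequences. For even $m$, every class is represented by an almost closed manifold. For odd $m$, a closed manifold with trivial class is $B$-bordant to a homotopy sphere.

For $n=4,8$ and $d\geq1$, let $b_d$ be the fiber of $\bo\an n\to\Sigma^nH\Z/d$, and let $B_d=\Omega^\infty b_d$. For $n=8$ and $d$ even, $H^9(B_d)$ has a unique nonzero element $\beta$. It restricts to the fundamental class of $\BO\an9$, and it pulls back to the class $\beta$ of the introduction.

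We use the following results.

\begin{thm}\label{thm:input}\
\begin{enumerate}
\item \cite[Theorem 1.7]{SZ} For $n\geq10$, the map $\dbar$ vanishes on $\cA_{2n+1}(\BO\an n)$.
\item \cite[Theorems 7.14 and 7.15]{SZ} For $n=4,8$, the map $\dbar\colon\cA_{2n+1}(B_d)\to\coker(J)_{2n}\cong\Z/2$ is zero if $4\mid d$ and onto otherwise.
\item \cite[Theorem 1.4]{BS} Let $k\geq3$. The homotopy $(2k-1)$-spheres that bound $(k-1)$-connected manifolds have trivial image in $\coker(J)$, unless $k=9$ or $12$. In these cases the image is $\{0,\eta\eta_4\}$ or $\{0,\eta^3\bar\kappa\}$ respectively.
\end{enumerate}
\end{thm}

Let $D_2$ denote the second extended power. For $b=\bo\an n$ and $m\leq3n-3$, the bar spectral sequence of \cite[\S2.1 and Proposition 3.3]{SZ} gives an exact sequence
\begin{equation}\label{eq:bar}
\pi_{m-1}D_2(\Sigma^{-1}b)\to\cA_m(\BO\an n)\to\pi_m(b\otimes b).
\end{equation}

\begin{lem}\label{lem:2group}
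If $n\geq5$ and $n\not\equiv3\bmod4$, then $\cA_{2n+2}(\BO\an n)$ is a finite $2$-group. It vanishes for $n\equiv5,6\bmod8$.
\end{lem}

\begin{proof}
After inverting $2$, the outer terms of \eqref{eq:bar} are summands of $\pi_{2n+3}(b\otimes b)$ and $\pi_{2n+2}(b\otimes b)$. For $4\mid n$ these are $\pi_3$ and $\pi_2$ of $\ko\otimes\ko[\frac12]$, which vanish. In the other cases they vanish because $b[\frac12]$ is $(n+2)$-connective. For $n\equiv5,6\bmod8$ the spectrum $b$ is itself $(n+2)$-connective.
\end{proof}

\subsection{Quadratic forms}\label{sec:forms}
Let $n\neq6$ be even. Put $B^\circ=\BO\an{n-2}$ if $n\equiv2\bmod8$, and $B^\circ=\BO\an n$ otherwise. Then $H^{n+1}(B^\circ)=0$. The Wu class $v_{n+2}$ also vanishes on $B^\circ$. Indeed, $v_j$ vanishes on $\BSpin$ unless $4\mid j$, on $\BO\an8$ unless $8\mid j$, and on $\BO\an j$ for $j>8$.

Write $K=K(\F,n+1)$. Brown \cite{Brown} gives an exact sequence
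\begin{equation}\label{eq:brown}
H_{n+2}(B;\F)\xrightarrow{v_{n+2}}\Z/2\to\pi_{2n+2}(MB\otimes K)\to H_{n+1}(B;\F).
\end{equation}
Hence $\pi_{2n+2}(MB^\circ\otimes K)=\Z/2$. For a closed or almost closed $B^\circ$-manifold $X^{2n+2}$ and $y\in H^{n+1}(X)$, let $q(y)\in\Z/2$ be the class of $(X,y)$. We use the following properties of $q$ \cite{Browder69,Brown}.
\begin{itemize}
\item It is a quadratic refinement of the intersection form.
\item Its Arf invariant $\kappa(X)$ is invariant under bordism relative to the boundary, and is the usual Kervaire invariant on framed manifolds.
\item It takes the value $1$ on the class dual to an embedded sphere with normal bundle $TS^{n+1}$.
\end{itemize}
A framed almost closed manifold $P$ has boundary $\kappa(P)\Sigma_K$. We therefore obtain a homomorphism lifting $\dbar$,
\begin{equation}\label{eq:dprime}
\partial'\colon\cA_{2n+2}(B^\circ)\to\Theta_{2n+1},\qquad \partial'[X]=\partial X-\kappa(X)\Sigma_K.
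\end{equation}
We also write $\partial'$ for its composite with $\cA_{2n+2}(B)\to\cA_{2n+2}(B^\circ)$ when $B$ is $(n-1)$-connected.

\begin{lem}\label{lem:eta}
Let $4\mid n$, and let $B$ be $(n-1)$-connected with $w_n=0$. Let $z\in\cA_{2n+1}(B)$. Then $q(y)$ vanishes on $\eta z$ for every $y\in H^{n+1}(B)$. If $\dbar z=0$, then $\partial'(\eta z)=0$.
\end{lem}

\begin{proof}
All Stiefel--Whitney classes of $B$ vanish through degree $n$. So the map from $\pi_{2n+1}(MB\otimes K)=H_n(B;\F)$ to $\pi_{2n+1}(\MSpin\otimes K)=H_n(\BSpin;\F)$ is zero. By \eqref{eq:brown}, $\pi_{2n+2}(MB^\circ\otimes K)$ injects into $\pi_{2n+2}(\MSpin\otimes K)$. Hence $q$ vanishes on $\eta\,\pi_{2n+1}(MB\otimes K)$, which proves the first claim.

If $\dbar z=0$, represent $z$ by a closed manifold $N$. Then $\eta z=[S^1\times N]$, and we have just seen that $q$ vanishes on the Lagrangian $H^{n+1}(N)\subset H^{n+1}(S^1\times N)$. Thus $\kappa(S^1\times N)=0$.
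\end{proof}

Suppose that a closed manifold $L$ is a two-sided hypersurface in a $B^\circ$-manifold $X^{2n+2}$. Collapsing onto a bicollar gives a map $\delta\colon H^n(L)\to H^{n+1}(X)$. The value $q(\delta u)$ is the image of the bordism class of $(L,u)$ under $\Sigma K(\F,n)\to K$, so it does not depend on $X$. It is linear in $u$, because $\delta u\cdot\delta u'=0$.

\begin{dfn}
For a closed $B^\circ$-manifold $L^{2n+1}$, define $\varphi\in H^{n+1}(L)$ by $\an{\varphi u,[L]}=q(\delta u)$ for all $u\in H^n(L)$.
\end{dfn}

The $B^\circ$-structure of $M$ is unique, so $\varphi$ is an invariant of $M$.

\subsection{Mapping tori}
The use of mapping tori to study inertia groups goes back to Wall; see \cite[\S15]{Stolz}.

\begin{dfn}
A \emph{torus for $M$} is an almost closed $(2n+2)$-manifold $T$ containing $M$ as a nonseparating hypersurface, such that both copies of $M$ include as homotopy equivalences into the result of cutting $\hat T$ along $M$.
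\end{dfn}

\begin{lem}\label{lem:torus}
The group $I(M)$ is the set of boundaries of tori for $M$. Any such torus $T$ has the following properties.
\begin{enumerate}
\item It admits a $\BO\an n$-structure, and $H^n(T;\pi)\to H^n(M;\pi)$ is injective for all coefficients $\pi$.
\item If $n$ is odd, its signature is zero.
\item Let $n\neq6$ be even. Then $\varphi$ extends to $T$, and $\kappa(T)=q(y)$ for every extension $y$. In particular $\kappa(T)=0$ if $\varphi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
There is an evident bordism from $M\sqcup\Sigma$ to $M\#\Sigma$. If $M\#\Sigma\cong M$, gluing these two boundary components gives a torus. Conversely, cut a torus along $M$ and drill out a tube from $\partial T$ to one end. The result is an $h$-cobordism from $M$ to $M\#\partial T$.

Part (1) follows from the Wang sequence and obstruction theory. The Wang sequence also shows, with field coefficients, that the image of $\delta$ is the kernel of restriction to $M$. This kernel is the orthogonal complement of the image of $\delta$, since $\an{\delta u\cdot y,[\hat T]}=\pm\an{u\cdot y|_M,[M]}$. So the image of $\delta$ is a Lagrangian, which proves (2).

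On this Lagrangian $q$ is linear, and so is given by pairing with some class $y$. The classes $y$ with this property are exactly the extensions of $\varphi$. If $\varphi=0$, then $y$ lies in the Lagrangian and $\kappa(T)=0=q(y)$. Otherwise choose a symplectic basis $e_i,f_i$ with the $e_i$ in the Lagrangian and $f_1=y$. Then $q(e_1)=1$ and $q(e_i)=0$ for $i>1$, so $\kappa(T)=q(y)$.
\end{proof}

\section{The kernel of the unit map}\label{sec:unit}

This section proves the following theorem.

\begin{thm}\label{thm:generic}
Let $n\geq5$, with $n\not\equiv3\bmod4$ and $n\neq8,9$. Let $X$ be an almost closed $\BO\an n$-manifold of dimension $2n+2$. Then $\partial X\in\bP_{2n+2}$. If $n\geq10$ is even, then $\partial X=\kappa(X)\Sigma_K$.
\end{thm}

\begin{cnv}
In Sections \ref{sec:unit} and \ref{sec:exceptional}, all spectra and groups are localized at $2$. This loses nothing, by Lemma \ref{lem:2group} and because $\Theta_9$ and $\Theta_{17}$ are $2$-groups. We write $\St$ for the Steenrod algebra.
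\end{cnv}

\subsection{The spectra $A[b]$}
We use a version of Stolz's spectrum $A[n]$ \cite{Stolz}. Let $b\to\bo\an n$ be a map of $n$-connective $\ko$-modules of finite type, and let $B=\Omega^\infty b$. The Thom diagonal, the Atiyah--Bott--Shapiro orientation, the counit and the module structure give a map
\[ MB/\Ss\to MB\otimes B\to\ko\otimes b\to b. \]
Let $A=A[b]$ be its fiber. The composite $\pi_mB\to\pi_m(MB/\Ss)\to\pi_mb$ is an isomorphism, so
\[ \pi_mA\cong\cA_m(B). \]
It also follows that $A$ has the same rational homology as $D_2b$ in degrees less than $3n$.

Recall that $H^*D_2b$ is spanned by classes $t^iP(v)$ of degree $2|v|+i$ and transfers $N(v,v')$, for $v,v'\in H^*b$. For $i\geq1$,
\begin{equation}\label{eq:nishida}
\Sq\bigl(t^iP(v)\bigr)=\sum_jt^i(1+t)^{i+|v|-j}P(\Sq^jv).
\end{equation}
For $i=0$ one adds $\sum_{j<k}N(\Sq^jv,\Sq^kv)$. In degrees less than $3n$, the fiber of $\Sigma^\infty B\to b$ is $D_2b$. The product $vv'$ restricts to $N(v,v')$, and the coboundary of $t^iP(v)$ is $\Sq^{|v|+1+i}v$; see \cite{Milgram,KuhnMcCarty}.

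Let $C$ be the cokernel of $H^*b\to\tilde H^*B$. Let $R$ be its kernel, shifted down by one degree.

\begin{lem}\label{lem:cohomology}
Suppose that $w_i(B)=0$ for $0<i\leq r$. Then $C$ is an $\St$-submodule of $H^*A$ in degrees at most $n+r$, and the quotient is $R$ in degrees less than $n+r$. In particular, $\dim H^jA=\dim H^jD_2b$ for $j<\min(n+r,3n-1)$.
\end{lem}

\begin{proof}
The Thom isomorphism $\tilde H^*B\cong H^*(MB/\Ss)$ is $\St$-linear through degree $n+r$. Since $H^*\ko$ is a cyclic $\St$-module, its classes of degrees $1,\dots,r$ pull back to zero in $MB$. So through degree $n+r$, the map $H^*b\to H^*(MB/\Ss)$ agrees with $H^*b\to\tilde H^*B$.
\end{proof}

By Stong \cite{Stong}, the first nonzero Stiefel--Whitney class of $\BO\an n$ has degree $2^{h(n-1)}$. Here $h(j)$ counts the integers $0<s\leq j$ congruent to $0,1,2$ or $4$ modulo $8$. For $B_d$ with $d$ even, we may take $r=2n-1$, because the first nonzero Stiefel--Whitney class lies in a degree which is a power of $2$. These bounds cover every use of Lemma \ref{lem:cohomology} below.

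For $4\mid n$, the next lemma also follows from a formula of Landweber and Stong \cite{LS}.

\begin{lem}\label{lem:LS}
Let $n\equiv0,2,4\bmod8$. Let $X$ be a $\BO\an n$-manifold of dimension $2n+2$ with $w_n(X)=0$. Then $\an{u\,\Sq^2u,[X]}=0$ for all $u\in H^n(X,\partial X;\Z)$.
\end{lem}

\begin{proof}
This characteristic number defines a homomorphism $\theta$ on the second term of the exact sequence
\[ \pi_{2n+2}D\to\pi_{2n+2}(\MSpin\otimes K(\Z,n))\to H_{n+2}(\BSpin)\to\pi_{2n+1}D, \]
where $D=D_2(\Sigma^nH\Z)$. The homotopy orbit spectral sequence gives $\pi_{2n+1}D=\Z/2$. The homomorphism $\theta$ vanishes on the image of the first term, because \eqref{eq:nishida} gives
\[ N(u,\Sq^2u)=\Sq^2P(u)+\tbinom n2\Sq^1(tP(u)). \]
It suffices to show that the image of $(X,u)$ in $H_{n+2}(\BSpin)$ has the form $4h$. For then $2h$ lifts to a class $z$, and $\theta(X,u)=\theta(2z)=0$.

This image comes from $H_{n+2}(X)$. For $n=4$ it is zero, since $H_6(\BSpin)=\Z/2$ is detected by $\Sq^2w_4$. For $n=8$ it is zero since $H_{10}(\BO\an8)=0$. For $n\geq10$, let $\BO\an{n'}$ be the preceding distinct stage of the Whitehead tower. Both maps $\BO\an n\to\BO\an{n'}\to\BSpin$ vanish on $H^{n+2}$: the first because $H^*\bo\an{n'}$ is cyclic, and the second by Stong's theorem. On $H_{n+2}$ each of them therefore has image divisible by $2$.
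\end{proof}

\subsection{The case $n\equiv0\bmod4$}
Suppose that $n$ is even, $\pi_nb=\Z$, $\pi_{n+1}b$ is finite, and Lemma \ref{lem:cohomology} applies with $r\geq n+3$. Let $u\in H^nb$ be the generator. Then $A$ is $2n$-connective, $H_{2n}A=\Z$, and $H_{2n+1}A$ is finite. The universal coefficient theorem and the Atiyah--Hirzebruch spectral sequence give
\begin{gather}
\dim(H_{2n+2}A\otimes\F)=\dim H^{2n+2}A-\dim H^{2n+1}A,\label{eq:dim}\\
\ker(\pi_{2n+2}A\to H_{2n+2}A)=\eta\,\pi_{2n+1}A.\label{eq:hur}
\end{gather}
We also use that a class $z\in H^jA$ with $\Sq^1z\neq0$ is nonzero on some element of order two in $H_jA$.

\begin{prop}\label{prop:0mod4}
Let $B=\BO\an n$ with $4\mid n$ and $n\geq12$, or let $B=B_d$ with $n=4$ and $d$ even. Then $\cA_{2n+2}(B)=\eta\,\cA_{2n+1}(B)$.
\end{prop}

\begin{proof}
If $8\mid n$, then $H^{n+1}b=H^{n+2}b=0$. So $H^{2n+1}A$ and $H^{2n+2}A$ both have dimension one, and $H_{2n+2}A=0$ by \eqref{eq:dim}.

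Otherwise $H^*b$ has basis $u,\Sq^2u,\Sq^3u$ through degree $n+3$, and \eqref{eq:dim} shows that $H_{2n+2}A$ is cyclic. In $C$ we have $\Sq^1(u\,\Sq^2u)=u\,\Sq^3u\neq0$. So $H_{2n+2}A=\Z/2$, detected by $u\,\Sq^2u$. The Hurewicz map is zero by Lemma \ref{lem:LS}. In both cases \eqref{eq:hur} finishes the proof.
\end{proof}

The same method gives a lemma needed in Section \ref{sec:lower}.

\begin{lem}\label{lem:twisted}
Let $n\equiv2\bmod8$, and let $b$ be the pullback of $\bo\an n\to\Sigma^nH\F\leftarrow\Sigma^nH\Z$. Then $\cA_{2n+1}(\Omega^\infty b)=\Z/2$.
\end{lem}

\begin{proof}
We have $H^{n+1}b=0$ and $\Sq^2u\neq0$. Restriction along the $\ko$-module map $\Sigma^n\ko\to b$ shows that $\Sq^iu\neq0$ for $i\geq10$. Thus $H^{2n+1}A$ is spanned by a class $a$ lifting $\Sq^{n+2}u\in R$, and $\Sq^1a$ lifts $\Sq^{n+3}u\neq0$. It follows that $H_{2n+1}A=\Z/2$, and that $\Sq^1a$ is the only nonzero class in $H^{2n+2}A$ vanishing on $H_{2n+2}A$.

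So $u\,\Sq^2u\in C$ does not vanish on $H_{2n+2}A$. By Lemma \ref{lem:LS}, the first map in Whitehead's exact sequence
\[ \pi_{2n+2}A\to H_{2n+2}A\to H_{2n}A\otimes\Z/2\to\pi_{2n+1}A\to H_{2n+1}A\to0 \]
is not onto. The second map is therefore onto, and $\pi_{2n+1}A=\Z/2$.
\end{proof}

\subsection{The case $n\equiv1\bmod8$}

\begin{prop}\label{prop:1mod8}
Let $8\mid k$ and $k\geq16$. The torsion subgroup of $\cA_{2k+4}(\BO\an k)$ is $\nu\,\cA_{2k+1}(\BO\an k)$.
\end{prop}

\begin{proof}
Let $A=\Sigma^{-2k}A[\bo\an k]$. By Lemma \ref{lem:cohomology}, a basis of $H^*A$ through degree $5$ consists of $u\,\Sq^4u$ and classes $a_j$ of degree $j$ lifting $\Sq^{k+1+j}u$. Modulo $C$, the Adem relations give
\[ \Sq^1a_1=a_2,\qquad\Sq^1a_3=a_4,\qquad\Sq^2a_2=a_4,\qquad\Sq^2a_3=a_5. \]
Together with the rational homology, this shows that $H_0A,\dots,H_4A$ are $\Z,\ \Z/2,\ 0,\ \Z/2,\ \Z$.

Consider total degree $4$ in the spectral sequence $H_p(A;\pi_q\Ss)\Rightarrow\pi_{p+q}A$. The term with $p=4$ is torsion-free, and the term with $p=0$ is zero. The terms with $p=2,3$ are killed by $d_2$, which is dual to $\Sq^2$. For $p=3$ this uses that $H_5A\to H_5(A;\F)$ is onto, as $H_4A$ is torsion-free. The remaining term is $H_1A\otimes\pi_3\Ss$, which is represented by $\nu\,\pi_1A$.
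\end{proof}

\subsection{The case $n\equiv2\bmod8$}
The idea of exploiting lower stages of the Whitehead tower in this residue class goes back to Schultz \cite{Schultz} and Stolz \cite{Stolz}.

\begin{prop}\label{prop:2mod8}
For $n\equiv2\bmod8$, the map $\pi_{2n+2}(\MO\an n/\Ss)\to\pi_{2n+2}(\MO\an{n-1}/\Ss)$ is zero.
\end{prop}

\begin{proof}
Put $k=n-1\geq9$ and $m=2n+2=2k+4$. Write $B=\BO\an k$ and $B'=\BO\an n$, with fundamental classes $u$ and $u'$. By \cite{Stong}, in degrees less than $3k$ the ring $H^*B$ is the unstable algebra generated by $u$ subject only to $\Sq^2u=0$. Also $w_i(B)=0$ for $0<i\leq k+5$, so the Thom isomorphisms below are $\St$-linear through degree $m+1$. We show that the image has Adams filtration at least $2$, and then that the target has no nonzero element of such filtration.

\emph{Step 1.} Let $z\in\pi_m(MB'/\Ss)$. Through degree $m+1$, the map $\tilde H^*B\to\tilde H^*B'$ is zero, so there is an extension
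\[ 0\to\Sigma\tilde H^*B'\xrightarrow{\delta}H^*(B,B')\to\tilde H^*B\to0. \]
The image of $z$ is zero in cohomology, and its class in $\Ext^1$ is the pushout of this extension along $z^*$. The map $z^*$ kills $\St u'$. So it suffices to split the extension after dividing by $\delta(\St u')$.

Coboundaries multiply trivially, so $H^*(B,B')/\delta(\St u')$ is a nonunital unstable algebra. The class $u$ lifts to a class $\tilde u$ in it. We have $\Sq^2\tilde u=0$, because in $H^*(B,B')$ this element lies in $\delta(H^nB')$. Hence $u\mapsto\tilde u$ extends to the required splitting.

\emph{Step 2.} We claim that $\Ext^s_{\St}(\tilde H^*B,\F)$ vanishes in stem $m$ for $s\geq2$. Put $b=\bo\an k$. The Adams spectral sequence of $b$ collapses and $\pi_mb=0$. By the exact sequence
\[ 0\to\Sigma R\to H^*b\to\tilde H^*B\to C\to0, \]
it suffices to show that $\Ext^s(C)$ and $\Ext^{s-1}(R)$ vanish in stem $m$ for $s\geq2$. Subtract $2k$ from all degrees in $C$ and $R$. We then need stem $4$, which depends only on degrees at most $5$.

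Through degree $k+5$, the module $H^*b=\Sigma^k\St/\St\Sq^2$ has basis
\[ u,\quad u_1=\Sq^1u,\quad u_3=\Sq^2u_1,\quad u_4=\Sq^4u,\quad u_5=\Sq^5u=\Sq^4u_1. \]
Since $H^*B$ is generated by the image of $H^*b$, the module $C$ is the span of the transfers in $H^*D_2b$, and $R$ is the quotient by them.

Thus $C$ has basis $uu_1,\ uu_3,\ uu_4,\ u_1u_3,\ uu_5,\ u_1u_4$ through degree $5$. By the Cartan formula, in this range it is generated by $g=uu_1$, $g'=uu_4$ and $uu_5$, with relations
\[ \Sq^1g=0,\qquad\Sq^4g+\Sq^1g'=0. \]
The module $R$ has basis $a_j=t^jP(u)$ for $j\geq0$ and $c_j=t^{j-2}P(u_1)$ for $j\geq2$, through degree $5$. Formula \eqref{eq:nishida} gives
\begin{gather*}
\Sq^1a_0=a_1,\quad\Sq^2a_0=c_2,\quad\Sq^3a_0=\Sq^4a_0=0,\quad\Sq^2a_1=a_3+c_3,\quad\Sq^3a_1=c_4,\\
\Sq^1a_2=a_3,\quad\Sq^2a_2=a_4+c_4,\quad\Sq^3a_2=a_5,\quad\Sq^2a_3=c_5.
\end{gather*}
So in this range $R$ is generated by $a_0$ and $a_2$, with relations
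\[ \Sq^3a_0=0,\qquad\Sq^4a_0=0. \]
There is no relation in degree $5$, so $\Ext^1(R)$ vanishes in stem $4$.

In both presentations, every syzygy of degree at most $6$ is a multiple of $\Sq^1$ applied to the first relation. For $C$ this holds because $\Sq^5\notin\St\Sq^1$. For $R$ it holds because the pairs $\Sq^2\Sq^3,\Sq^1\Sq^4$ and $\Sq^3\Sq^3,\Sq^2\Sq^4$ are linearly independent. So in stems at most $4$ and filtrations at least $2$, there is only an $h_0$-tower. It lies in stem $1$ for $C$ and in stem $2$ for $R$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For $n\equiv5,6\bmod8$ use Lemma \ref{lem:2group}. For $4\mid n$, Proposition \ref{prop:0mod4}, Theorem \ref{thm:input}(1) and Lemma \ref{lem:eta} give $\partial'[X]=0$. For $n\equiv2\bmod8$, the class $[X]$ is zero in $\cA_{2n+2}(B^\circ)$ by Proposition \ref{prop:2mod8}, so again $\partial'[X]=0$.

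Finally let $n\equiv1\bmod8$, with $n\geq17$. The class $[X]$ is torsion, so by Proposition \ref{prop:1mod8} its image in $\cA_{2n+2}(\BO\an{n-1})$ has the form $\nu z$. Theorem \ref{thm:input}(1) gives $\dbar z=0$, so $\dbar[X]=0$.
\end{proof}

\section{Exceptional cases}\label{sec:exceptional}

We need some notation, which is also used in Section \ref{sec:lower}. A map $Y\to\BO$ has a Moore--Postnikov factorization $Y\to B_Y\to\BO$. Here the first map is $(n+1)$-connected, and the fiber of the second has no homotopy above degree $n$. When the map is $\xi\colon S^n\to\BO$, we write $B_\xi$ for $B_Y$.

\subsection{The cases $n=4,8$}

\begin{prop}\label{prop:48}
Let $n=4$ or $8$.
\begin{enumerate}
\item The group $\partial'\cA_{2n+2}(B_2)$ has order two. Its generator $\Sigma_E$ represents $\eta\varepsilon$ if $n=4$, and $\eta\eta_4$ if $n=8$.
\item On $\cA_{2n+2}(B_4)$ we have $\partial'=0$ if $n=4$, and $\partial'=q(\beta)\Sigma_E$ if $n=8$.
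\item We have $\partial'\cA_{2n+2}(\BO\an n)=\an{\Sigma_K,\Sigma_E}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbb P$ be $\mathbb{HP}^2$ or $\mathbb{OP}^2$, and give $S^1\times S^1$ the Lie framing. By Sullivan's product formula, the normal map $\mathbb P\times S^1\times S^1\to\mathbb P\times S^2$ has Kervaire surgery obstruction one, since $\mathbb P$ has odd Euler characteristic. Its target has no middle cohomology, so $\kappa(\mathbb P\times S^1\times S^1)=1$; compare \cite{BP}. Hence
\begin{equation}\label{eq:plane}
\partial'(\eta^2[\mathbb P])=\Sigma_K.
\end{equation}

\emph{The case $n=4$.} Parts (1) and (2) follow from Proposition \ref{prop:0mod4}, Theorem \ref{thm:input}(2) and Lemma \ref{lem:eta}, since $\eta\varepsilon\neq0$ in $\coker(J)_9$. The image of $\dbar$ on $\cA_{10}(\BSpin)$ lies in the kernel of $\coker(J)_9\to\pi_9\ko$, which is $\{0,\eta\varepsilon\}$. Together with \eqref{eq:plane} this gives (3).

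\emph{The case $n=8$.} Let $X_0$ be the plumbing of $TS^9$ with a stably nontrivial rank $9$ bundle over $S^9$. The class $\beta$ is dual to the first sphere, so $q(\beta)=1$. Thus $X_0$ generates $\cA_{18}(\BO\an9)$, which is $\Z/2$ by \cite{Wall62}. Theorem \ref{thm:input}(3) gives $\dbar[X_0]=\eta\eta_4$.

We first show that for even $d$,
\begin{equation}\label{eq:gen8}
\cA_{18}(B_d)=\eta\,\cA_{17}(B_d)+\an{[X_0]}.
\end{equation}
Through degree $10$, $H^*b_d$ has basis $u,\beta,\Sq^2u,\Sq^1\beta$. So $H^{17}A$ and $H^{18}A$ have dimensions $2$ and $4$, and $H_{18}A$ has two generators by \eqref{eq:dim}. The operation $\Sq^1$ takes $u\,\Sq^2u$ to $u\,\Sq^3u\neq0$ in $C$. It takes $\Sq^{10}\beta$ to $\Sq^{11}\beta$ in $R$, and this is nonzero by restriction to $\bo\an9$. Hence $H_{18}A=(\Z/2)^2$, and $u\,\Sq^2u$ is nonzero on it. By Lemma \ref{lem:LS} and \eqref{eq:hur}, the subgroup $\eta\,\cA_{17}(B_d)$ has index at most two. It does not contain $[X_0]$, by Lemma \ref{lem:eta}. This proves \eqref{eq:gen8}.

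Next let $b=\bo\an8=\Sigma^8\ko$. We claim that $\cA_{18}(\BO\an8)$ has order at most $4$. Consider the cofiber sequence $\Sigma D_2(\Sigma^{-1}b)\to D_2b\to b\otimes b$, whose second map is the transfer. We have $\pi_{19}(b\otimes b)=0$. On $\pi_{18}$ the transfer is the Kahn--Priddy surjection $\pi_2^s(\RR P^\infty_+)=(\Z/2)^2\to\pi_2\Ss$. So both outer terms of \eqref{eq:bar} have order two for $m=18$, which proves the claim.

The Thom diagonal, the diagonal of $\BO\an8$, and multiplication in $\ko$ define a homomorphism
\[ \omega\colon\cA_{18}(\BO\an8)\to\pi_{18}(\ko\otimes b\otimes b)\to\pi_2\ko. \]
Since $\alpha^2=1$ on $\mathbb{OP}^2$, we have $\omega(\eta^2[\mathbb{OP}^2])=\eta^2$. So $\ker\omega$ has order at most two.

On $\cA_{18}(B_2)$ the map $\omega$ factors through $\pi_{18}(\ko\otimes b_2\otimes b_2)$. The Hurewicz image there is given by the characteristic numbers
\[ u\,\Sq^2u,\qquad u\,\Sq^1\beta=\Sq^1(u\beta),\qquad\beta^2=\Sq^1\Sq^8\beta. \]
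These vanish, by Lemma \ref{lem:LS} and orientability. The map $b_2\to b$ is zero in cohomology, and is applied to two factors. So the value of $\omega$ has Adams filtration at least $3$ in $\pi_2\ko$, and is zero.

Therefore the image of $\cA_{18}(B_2)$ in $\cA_{18}(\BO\an8)$ is $\{0,[X_0]\}$. This proves (1), with $\Sigma_E=\partial'[X_0]$. It also shows that $[X_0]$ and $\eta^2[\mathbb{OP}^2]$ generate $\cA_{18}(\BO\an8)$, which gives (3). For (2), both sides vanish on $\eta\,\cA_{17}(B_4)$ by Theorem \ref{thm:input}(2) and Lemma \ref{lem:eta}. They agree on $[X_0]$, so \eqref{eq:gen8} applies.
\end{proof}

\begin{lem}\label{lem:xi48}
Let $n=4$ or $8$, and let $\xi\in\pi_n\BO$ be $d$ times a generator. Then $\partial'\cA_{2n+2}(B_\xi)$ is $\an{\Sigma_K,\Sigma_E}$ if $d$ is odd, and $\an{\Sigma_E}$ if $d\equiv2\bmod4$.
\end{lem}

\begin{proof}
For odd $d$ the map $B_\xi\to\BO\an n$ is a $2$-local equivalence, and Proposition \ref{prop:48}(3) applies.

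Let $d\equiv2\bmod4$, so that $B_\xi$ maps to $B_2$. Choose $\gamma$ with $\gamma\oplus\RR=TS^{n+1}$. Let $L$ be the plumbing of $\gamma$ with the rank $n+1$ bundle $-\xi$ over $S^n$. This is a $B_\xi$-manifold. By \cite[Lemma 1.1]{Frank}, its Frank invariant is represented by
\[ (\pm d\,\iota_n)\circ J(\gamma)=\pm d\,J(\gamma)+\tbinom{\pm d}2[\iota_n,\iota_n]\circ HJ(\gamma)\in\pi_{2n}S^n. \]
This group has exponent two. Also $HJ(\gamma)=\eta$, because $S^{n+1}$ does not have two independent vector fields. So the invariant is $[\iota_n,\iota_n]\circ\eta$, which is $\Sigma\nu'\circ\eta_7$ or $\Sigma\sigma'\circ\eta_{15}$. By \cite[Theorem 1.12 and Proposition 9.9]{SZ}, $\dbar[L]$ is then $\varepsilon$ or $\eta_4$. Hence $\partial'(\eta[L])=\Sigma_E$.
\end{proof}

\subsection{The case $n=9$}

\begin{lem}\label{lem:xi9}
If $\xi\in\pi_9\BO$ is nonzero, then $\dbar\colon\cA_{20}(B_\xi)\to\coker(J)_{19}=\Z/2\{\bar\sigma\}$ is onto.
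\end{lem}

\begin{proof}
The space $B_\xi$ is the pullback of $\BO\an9\to K(\F,9)\leftarrow K(\Z,9)$. So $MB_\xi$ is an $\mathbb E_\infty$-ring, and $J(\xi)=\eta\sigma$ is zero in it. Hence the composite
\[ D_2\Ss^8\xrightarrow{D_2(\eta)}D_2\Ss^7\xrightarrow{D_2(\sigma)}D_2\Ss\to\Ss \]
becomes null in $MB_\xi$. It suffices to show that this composite hits $\bar\sigma$.

The cofiber sequence $\Sigma D_2\Ss^7\to D_2\Ss^8\to\Ss^{16}$ gives $\pi_{19}D_2\Ss^7\cong\pi_4^s(\RR P^\infty_+)=\Z/2$. We describe its generator in two ways. Let $u$ be the bottom class of $\Ss^7$ or $\Ss^7\cup_\eta e^9$. By \eqref{eq:nishida},
\[ \Sq^4(t^2P(u))=t^2P(\Sq^2u), \]
which is zero in $D_2\Ss^7$.

First, $D_2\Ss^7=\Sigma^7\RR P_7^\infty$ contains $\Ss^{14}\cup_\eta e^{16}$. A coextension of $\nu$ on the $16$-cell is detected by the functional operation $\Sq^4$ on $t^2P(u)$, so it is the generator. Its image in $\pi_{19}\Ss$ lies in $\an{\sigma^2,\eta,\nu}$. Up to sign, this bracket is contained in $\an{\nu,\eta\sigma,\sigma}$, the bracket defining $\bar\sigma$ \cite[Chapters XII and XIV]{Toda}.

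Second, the $19$-cell of $D_2\Ss^8$ is spherical, because the $19$-skeleton is $\Sigma^{16}\RR P^3_+$. Let $z\in\pi_{19}D_2\Ss^8$ be a class carried by this cell. The cofiber of $D_2(\eta)$ maps to $D_2(\Ss^7\cup_\eta e^9)$. The class $t^2P(\Sq^2u)$ is nonzero on the cone on $z$, since $\Sigma D_2\Ss^8\to D_2\Ss^9$ is onto in mod $2$ homology. So the same functional operation detects $D_2(\eta)z$, and this class is also the generator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unit}]
For $n\equiv3\bmod4$ we have $\BO\an n=\BO\an{n+1}$, and Theorem \ref{thm:input}(3) applies. The other cases are Theorem \ref{thm:generic}, Proposition \ref{prop:48}(3) and Lemma \ref{lem:xi9}. The statement about homotopy spheres follows by surgery below the middle dimension.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We now work integrally and construct tori with prescribed invariants. The first step is an argument in the style of Kreck's modified surgery \cite{Kreck}.

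\begin{prop}\label{prop:realize}
Let $B\to\BO$ be a map from an $(n-1)$-connected space of finite type. Let $\ell\colon M\to B$ be a $B$-structure which is an isomorphism on $\pi_n$. Choose a subgroup $\Pi$ with $\Pi+\ell_*\pi_{n+1}M=\pi_{n+1}B$.

Then every almost closed $B$-manifold $X^{2n+2}$ is $B$-bordant relative to its boundary to a boundary connected sum $T\natural N$, where
\begin{itemize}
\item $T$ is a torus for $M$, with a $B$-structure extending $\ell$;
\item $N$ is almost closed and $n$-connected, and $\pi_{n+1}N\to\pi_{n+1}B$ has image in $\Pi$.
\end{itemize}
\end{prop}

\begin{proof}
The manifold $X$ is bordant to $\partial(M\times D^2)\#X$. Cut this along $M\times\{1\}$. By surgery in the interior, we obtain a bordism $W$ whose map to $B$ is $(n+1)$-connected. Its boundary consists of $\partial X$ and two copies $M_\pm$ of $M$. Let $\hat W$ be $W$ with $\partial X$ coned off.

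Both inclusions $M_\pm\to\hat W$ are isomorphisms on homology through degree $n$. By duality, $H_*(\hat W,M_\pm)$ is free and concentrated in degree $n+1$, and these two groups are perfectly paired. Moreover $H_{n+1}\hat W$ surjects onto both. So both surjections have as kernel the radical of the intersection form, and the induced form on the quotient is unimodular.

The Hurewicz map $\pi_{n+1}W\to H_{n+1}W$ is onto. Choose classes in $\pi_{n+1}W$ lifting a basis of the quotient. By adding classes from $\pi_{n+1}M_-$, we may arrange that they map into $\Pi$. The resulting map from a wedge of spheres is homotopic to an embedded thickening $N\subset W$ \cite{WallThick}. The form on $N$ is unimodular, so $N$ is almost closed.

Remove $N$, together with a tube joining it to $\partial X$, and glue $M_+$ to $M_-$. The result $T$ is a torus, because $H_{n+1}N\to H_{n+1}(\hat W,M_\pm)$ is an isomorphism. By construction $T\natural N$ is bordant to $X$.
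\end{proof}

For even $n\neq6$, define $B_M$ by the Moore--Postnikov factorization
\[ M\xrightarrow{\ell}B_M\to\BO\times K(\F,n+1) \]
of the map classifying the stable normal bundle and $\varphi$, with $\ell$ an $(n+1)$-connected map. Let $y\in H^{n+1}(B_M)$ be the resulting extension of $\varphi$. For odd $n$, define $B_M$ in the same way without the second factor.

Proposition \ref{prop:realize} applies with $\Pi=0$, so that $N\to B_M$ is null. Thus every almost closed $B_M$-manifold $X$ gives a torus $T$ with $[T]=[X]$ in $\cA_{2n+2}(B_M)$. For even $n\neq6$, Lemma \ref{lem:torus}(3) and \eqref{eq:dprime} give
\begin{equation}\label{eq:realize}
\partial'[X]+q_X(y)\,\Sigma_K\in I(M).
\end{equation}

Suppose given a map $Y\to M$ and an extension of $\varphi|_Y$ to $B_Y$. Then $Y\to B_M$ extends to $B_Y$ compatibly with the maps to $\BO\times K(\F,n+1)$. Indeed, $B_Y$ is built from $Y$ with cells of dimension at least $n+2$, so the obstruction groups vanish. Taking $Y=S^n$ and the zero extension gives the following.

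\begin{lem}\label{lem:xi}
Let $\xi\in\pi_n\BO$ be a value of $\alpha$. Then the image of $I(M)$ in $\coker(J)$ contains $\dbar\cA_{2n+2}(B_\xi)$. If $n\neq6$ is even, then $I(M)$ contains $\partial'\cA_{2n+2}(B_\xi)$.\qed
\end{lem}

The group $H_{n+1}(M;\F)$ is spanned by the top classes $[Y]$ of maps $Y\to M$, where $Y$ is $S^{n+1}$ or a Moore space $S^n\cup_ke^{n+1}$ with $k\geq2$ even. Each such map gives a useful $B_M$-manifold.

\begin{prop}\label{prop:moore}
Let $n\neq6$ be even, and let $Y\to M$ be as above. There is an almost closed $B_M$-manifold $X^{2n+2}$ with $q_X(w)=\an{w,[Y]}$ for all $w\in H^{n+1}(B_M)$.
\end{prop}

\begin{proof}
If $Y=S^{n+1}$, let $X$ be the plumbing of two disk bundles over $S^{n+1}$. Choose the first so that its total space has the stable normal bundle pulled back from $M$, and let the second be $TS^{n+1}$. Map $X$ to $Y$ by collapsing the second sphere. The generator of $H^{n+1}(Y)$ pulls back to the class dual to the second sphere, on which $q=1$.

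Let $Y$ be a Moore space. Then $\pi_nB_Y=\Z/k$. Also $\pi_{n+1}B_Y=0$: the group $\pi_{n+1}\BO$ vanishes unless $8\mid n$, and in that case $\alpha|_Y=0$. Let $z\in H^{n+1}(B_Y;\Z)$ be the Bockstein of the fundamental class. Its reduction generates $H^{n+1}(B_Y)\cong H^{n+1}(Y)$. So $B_Y$ maps to $B_M$, and it suffices to find a $B_Y$-manifold with $q(z)=1$.

Let $B'$ be the pullback of $B_Y\to K(\Z/k,n)\leftarrow K(\Z,n)$, with fundamental class $u\in H^n(B';\Z)$. Then $B'\to B_Y$ is the principal $K(\Z,n)$-bundle classified by $z$. We claim that
\[ \cA_{2n+1}(B')_{(2)}=\Z/2. \]
If $\alpha|_Y\neq0$, then $n\equiv2\bmod8$ and this is Lemma \ref{lem:twisted}. If $\alpha|_Y=0$, then $B'\simeq K(\Z,n)\times\BO\an{n+2}$, and the group is $\pi_{2n+1}^sK(\Z,n)=\pi_{2n+1}D_2(\Sigma^nH\Z)=\Z/2$.

There is a closed $B'$-manifold $L^{2n+1}$ with $\an{\varphi u,[L]}=1$. To construct it, choose $\gamma$ with $\gamma\oplus\RR=TS^{n+1}$, and plumb it with the rank $n+1$ bundle over $S^n$ determined by $\alpha|_Y$. The class $u$ is dual to $S^{n+1}$, so $q(\delta u)=1$. The boundary of the plumbing is standard. If $\alpha|_Y=0$, this is because the plumbing is a punctured sphere bundle; otherwise it follows from Theorem \ref{thm:input}(1). Cap it off with a disk.

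Use the principal action to translate the $B'$-structure of $L$ by $u\in H^n(L;\Z)$. This gives a $B'$-manifold $L'$ with the same underlying $B_Y$-structure, whose fundamental class is $(1+k)u$. As $k$ is even, $L'$ also has $\an{\varphi u,[L']}=1$. So the classes of $L$ and $L'$ in $\cA_{2n+1}(B')_{(2)}$ are both nonzero, and hence equal. After replacing $L$ by an odd multiple, there is a connected $B'$-manifold $W$ whose boundary consists of $-L$, $L'$ and a homotopy sphere.

Glue $L$ to $L'$ to obtain an almost closed $B_Y$-manifold $X$. The class $z$ is trivialized on $W$, and its trivializations on the two ends differ by $u$. Hence $z=\pm\delta u$ on $X$, and $q(z)=\an{\varphi u,[L]}=1$.
\end{proof}

One more construction is needed in dimension $17$.

\begin{lem}\label{lem:extra}
Let $n=8$. If $4\mid d$, $\beta=0$ and $\varphi\neq0$, then $I(M)\not\subset\bP_{18}$.
\end{lem}

\begin{proof}
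Let $B=B_M\times\BO\an9$, mapping to $B_4$ by Whitney sum. The class $\beta$ vanishes on $B_M$, since $H^9(B_M)$ injects into $H^9(M)$. So on $B$ it is the fundamental class of the second factor.

We claim that there is an almost closed $B$-manifold $X^{18}$ with $\an{y\beta,[\hat X]}=1$. Choose $Y\to M$ as above with $\an{\varphi,[Y]}=1$. The normal bundle of $M$ is trivial on $Y$. If $Y=S^9$, plumb a trivial bundle over $Y$ with a stably nontrivial bundle over a second $9$-sphere, and map the second sphere to $\BO\an9$.

If $Y$ is a Moore space, then $K(\Z/k,8)\times\BO\an9$ maps to $B$. We repeat the gluing construction of Proposition \ref{prop:moore} with $B'=K(\Z,8)\times\BO\an9$. For $L$ take the sphere bundle of $\zeta\oplus\RR$, where $\zeta$ is a stably nontrivial rank $8$ bundle over $S^9$. Let $u$ be dual to a section, so that $\an{u\beta,[L]}=1$. There is an exact sequence
\[ \pi_{17}^sK(\Z,8)\to\pi_{17}(\MO\an9\otimes K(\Z,8))\to\pi_{17}\bigl((\MO\an9/\Ss)\otimes K(\Z,8)\bigr). \]
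Its outer terms have order two, and are detected by $\varphi u$ and $u\beta$ respectively. So replacing $u$ by $(1+k)u$ does not change the bordism class of $L$. Gluing gives $X$ with $y=\delta u$, which proves the claim.

Apply Proposition \ref{prop:realize} with $\Pi=0\times\pi_9\BO\an9$. The class $y$ vanishes on $N$, so $\an{y\beta,[\hat T]}=1$. Since $\beta|_M=0$, we have $\beta=\delta v$ on $T$ for some $v$. Therefore
\[ q(\beta)=\an{\varphi v,[M]}=\an{y\beta,[\hat T]}=1. \]
By Proposition \ref{prop:48}(2), $\partial T\equiv\Sigma_E$ modulo $\Sigma_K$.
\end{proof}

\section{Determination of inertia groups}\label{sec:det}

We now prove Theorem \ref{thm:main}. Throughout, $T$ denotes a torus for $M$.

\subsection{The case of even $n$}
If $n=6$, then $\partial T\in\bP_{14}=0$ by Theorem \ref{thm:generic}.

If $n\geq10$, then $\partial'=0$ and $\partial T=\kappa(T)\Sigma_K$ by the same theorem. If $\varphi=0$, this vanishes by Lemma \ref{lem:torus}(3). If $\varphi\neq0$, choose $Y\to M$ with $\an{\varphi,[Y]}=1$. Then Proposition \ref{prop:moore} and \eqref{eq:realize} give $\Sigma_K\in I(M)$. This proves part (1).

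Now let $n=4$ or $8$. Proposition \ref{prop:48}(3) gives $I(M)\subset\an{\Sigma_K,\Sigma_E}$. If $d$ is odd, equality holds by Lemmas \ref{lem:xi48} and \ref{lem:xi}. By Lemma \ref{lem:torus}(1), $T$ has a $B_2$-structure if $2\mid d$, and a $B_4$-structure if $4\mid d$.

Suppose that $d\equiv2\bmod4$. Then $\Sigma_E\in I(M)$ by Lemmas \ref{lem:xi48} and \ref{lem:xi}. Modulo $\Sigma_E$, the map $\partial'$ vanishes on $B_2$-manifolds. So the argument for part (1) applies modulo $\Sigma_E$, and gives the second row of the table. If $4\mid d$ and $n=4$, that argument applies unchanged, by Proposition \ref{prop:48}(2).

Finally let $4\mid d$ and $n=8$. Writing $\beta_T$ for the class $\beta$ of $T$, we have
\[ \partial T=\kappa(T)\Sigma_K+q(\beta_T)\Sigma_E. \]
If $\varphi=0$, then $\kappa(T)=0$. If $\beta=\varphi$, then $\beta_T$ extends $\varphi$, so $\kappa(T)=q(\beta_T)$. These two facts give the upper bounds in the last two rows.

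For the lower bounds, Proposition \ref{prop:moore} and \eqref{eq:realize} show that
\[ \an{\varphi,z}\Sigma_K+\an{\beta,z}\Sigma_E\in I(M)\qquad\text{for all }z\in H_9(M;\F). \]
These elements generate the group in the table, except when $\beta=0$ and $\varphi\neq0$. In that case they give $\Sigma_K$, and Lemma \ref{lem:extra} gives the rest. This proves part (4).

\subsection{The case $n\equiv1\bmod4$}
We first show that $I(M)\cap\bP_{2n+2}=0$. Suppose that $\partial T=\partial P$ with $P$ parallelizable. The rational cohomology of $T$ lies in degrees $0,1,n,n+1,n+2,2n+1$, none of which is a positive multiple of $4$. So $T\cup-P$ is a closed spin manifold whose decomposable Pontryagin numbers vanish. By Brumfiel \cite{Brumfiel}, the signature of such a manifold is divisible by $8|\bP_{2n+2}|$. Since $T$ has signature zero, $\partial P$ is the standard sphere.

Thus $I(M)$ injects into $\coker(J)_{2n+1}$. For $n\neq9$ its image is zero, by Theorem \ref{thm:generic}. Let $n=9$. If $\alpha=0$, then $T$ has a $\BO\an{10}$-structure by Lemma \ref{lem:torus}(1), and the image is zero by Theorem \ref{thm:input}(3). If $\alpha\neq0$, the image is all of $\coker(J)_{19}$ by Lemmas \ref{lem:xi9} and \ref{lem:xi}. This proves part (2).

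\subsection{The case $n\equiv3\bmod4$}
Let $n\geq11$. We use three results of Wall \cite{Wall62,Wall67}; see also \cite[Chapters 1 and 2]{Cro}.
\begin{itemize}
\item After adding a homotopy sphere, which changes neither $I(M)$ nor $\rho$, the manifold $M$ bounds a handlebody $V$ built from $D^{2n+2}$ with $(n+1)$-handles.
\item Such handlebodies correspond bijectively to isomorphism classes of pairs $(H,\chi_V)$. Here $H=H_{n+1}V$ carries an even symmetric form, possibly degenerate, and $\chi_V\in H^*=H^{n+1}(V;\Z)$.
\item An almost closed handlebody $X$ of signature zero has boundary $\frac12\chi_X^2\,\Sigma_Q$.
\end{itemize}

Write $H=\Lambda\oplus H_0$, where $H_0$ is the radical. Then $G=\Lambda^*/\Lambda\oplus H_0^*$. The form $\psi$ is the reduction of $\tilde\psi(a)=\frac12a\cdot a$ on $\Lambda^*$; its overall sign does not affect $\rho$. If $\chi$ is not torsion, we can choose the complement $\Lambda$ so that $x\in H_0^*$, because $x$ is primitive modulo torsion. Then
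\[ \chi_V=dx+\tilde c,\qquad\tilde c\in\Lambda^*. \]
If $\chi$ is torsion, we use the same notation with $d=0$. For $\tilde s\in\Lambda^*$ lifting $s\in G_{\mathrm{tor}}$, put
\[ m(\tilde s)=\tilde\psi(\tilde c)-\tilde\psi(\tilde c-d\tilde s)=-d\bigl(d\,\tilde\psi(\tilde s)-\tilde c\cdot\tilde s\bigr). \]
Call $s$ \emph{admissible} if $c-ds$ lies in the orbit of $c$ under $\mathrm{Aut}(G_{\mathrm{tor}},\psi)$. In that case $m(\tilde s)$ is an integer. By the definition of $\rho$, the group $\rho\Z$ is generated by $d$ and the integers $m(\tilde s)$ with $s$ admissible.

\emph{The upper bound.} Cut $T$ along $M$, and cap off the two ends with $V$ and $-V$. We obtain an $n$-connected almost closed manifold $X$ of signature zero, with $\partial X=\partial T$. Comparing the two ends gives an automorphism $F$ of $G$ which fixes $\chi$.

By the Mayer--Vietoris sequence, a pair $(a,a')\in H^*\times H^*$ is the restriction of a class in $H^{n+1}(X;\Z)$ exactly when $F[a]=[a']$. If $a,a'\in\Lambda^*$, such a class has square $a\cdot a-a'\cdot a'$. The form of $X$ is even, so $F$ preserves $\psi$.

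If $d=0$, then $\chi_X$ restricts to $(\tilde c,\tilde c)$, so $\chi_X^2=0$. Otherwise $F(x)=x+s$ for some torsion element $s$, and $F(c)=c-ds$. So $s$ is admissible. Choose $w\in H^{n+1}(X;\Z)$ restricting to $(x,x+\tilde s)$. Then $\chi_X-dw$ restricts to $(\tilde c,\tilde c-d\tilde s)$, and
\[ \tfrac12\chi_X^2\equiv\tfrac12(\chi_X-dw)^2=m(\tilde s)\pmod d. \]
In both cases $\partial T$ is a multiple of $\rho\,\Sigma_Q$.

\emph{The lower bound.} We may assume $d>0$. Let $U$ be the hyperbolic plane, with isotropic basis $e,f$ and $e\cdot f=1$. Let $U_m$ be the handlebody with data $(U,e+mf)$, so that $\partial U_m=m\Sigma_Q$. Replace $V$ by $V\natural U_0\natural U_0$, which does not change $M$. By Nikulin \cite[Theorem 1.14.2]{Nik}, every automorphism of $(\Lambda^*/\Lambda,\psi)$ then lifts to an isometry of $\Lambda$.

Let $s$ be admissible, with lift $\tilde s$. There is then an isometry $\Phi$ of $\Lambda$, and an element $v\in\Lambda$, with $\Phi\tilde c+v=\tilde c-d\tilde s$. We apply three isometries of $H\oplus U$ to the class $dx+\tilde c+e$ of $V\natural U_0$.
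\begin{enumerate}
\item The isometry $\Phi$ takes it to $dx+\Phi\tilde c+e$.
\item The Eichler transformation
\[ e\mapsto e+v-\tilde\psi(v)f,\qquad f\mapsto f,\qquad a\mapsto a-(a\cdot v)f\quad(a\in\Lambda) \]
takes this to $dx+(\tilde c-d\tilde s)+e+mf$ for some $m$. Comparing squares in $\Lambda^*\oplus U$ gives $m=m(\tilde s)$.
\item Choose $h\in H_0$ with $x(h)=1$. Consider the isometry given by $a\mapsto a+(\tilde s\cdot a)h$ on $\Lambda$ and the identity on $H_0\oplus U$. It pulls the last class back to $dx+\tilde c+e+mf$.
\end{enumerate}
Hence $V\natural U_0\cong V\natural U_{m(\tilde s)}$, and taking boundaries gives $m(\tilde s)\Sigma_Q\in I(M)$.

The element $s=0$ is admissible. Since $V$ has a summand $U_0$, it has an isotropic lift $\tilde s\in\Lambda$ with $\tilde c\cdot\tilde s=1$, and for this lift $m(\tilde s)=d$. So $d\,\Sigma_Q\in I(M)$ as well, and therefore $\rho\,\Sigma_Q\in I(M)$. This proves part (3), and completes the proof of Theorem \ref{thm:main}.\qed

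\end{document}
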